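\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\coker}{coker}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
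\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title{Stability conditions on non-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Bridgeland stability conditions on every compact complex surface,
and on every positive principal elliptic bundle over a projective manifold; the
latter class contains the classical Hopf manifolds and the Calabi--Eckmann
manifolds of all dimensions. On these bundles, no stability condition is
numerical. When the base is a curve, we identify the stability manifold with
the product of $\CC$ and the complexified ample cone of the relative Jacobian.
\end{abstract}

\maketitle

\section{Introduction}

Whether the derived category of a compact complex manifold carries a stability
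condition has been a basic question since Bridgeland introduced the notion
\cite{Br1}. For projective manifolds the answer is now known to be positive:
surfaces were treated in \cite{Br2,AB}, and the general case was recently
settled by Li \cite{Li} (see also \cite{LLL}). There are results for some
non-algebraic K\"ahler manifolds as well, notably generic K3 surfaces
\cite{HMS} and generic tori \cite{Me}. To our knowledge, however, no stability
condition has been found on a manifold that is not bimeromorphic to a K\"ahler
one, not even on a Hopf surface. The difficulty is that curves may then be
homologous to zero, so that the usual central charges do not see them; the
Gauduchon degree does see them, but it does not factor through a lattice. In
this article, we solve the existence problem for all compact complex surfaces,
and for a class of non-K\"ahler manifolds of arbitrary dimension.

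This class consists of the principal bundles $\pi: X \rightarrow B$, with fibre
an elliptic curve $T$ and projective base $B$, that are {\em positive} in the
sense of Verbitsky \cite{Ve}: some ample class of $B$ pulls back to zero.
Sheaves on $X$ are described by their {\em spectral covers} in the relative
Jacobian $J = B \times T^\ast$ \cite{BM1}, or more precisely by twisted sheaves
on $J$ \cite{BM2,Be,BHT}. Positivity forces each component of a spectral cover
to be a curve or to lie in a slice $B \times \{t\}$. The derived category of
$X$ is thus assembled from copies of that of $B$ and from curves that meet them
in points only, and this allows us to glue stability conditions.

We prove that every compact complex surface (Theorem \ref{surfaces}) and every
positive elliptic bundle (Theorem \ref{bundles}) carries a stability condition
in the usual strong sense: it has the support property with respect to a
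lattice of finite rank, and all skyscraper sheaves are stable of the same
phase. In general, the lattice cannot be topological. On a positive elliptic
bundle, no central charge of a stability condition factors through the Chern
character (Theorem \ref{no numerical}); on a surface, there is such a stability
condition with stable skyscraper sheaves of equal phase if and only if no
non-zero effective divisor is homologous to zero
(Theorem \ref{numerical surfaces}). For non-algebraic surfaces, the Gauduchon
degree is a natural substitute for the missing invariant. With this choice, we
determine the whole space of stability conditions of a non-K\"ahler principal
elliptic bundle over a curve (Theorem \ref{stab}):
\[ \Stab(X) \cong \CC \times
\{ \beta + i\omega \in NS(J)_\CC \ : \ \omega \text{ is ample} \}. \]

The plan is the following. The second section collects the facts on coherent
sheaves that we need and constructs two integer-valued substitutes for the
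degree. The existence theorems are proven in the third section. For surfaces,
the main input is an inequality of B\u{a}nic\u{a} and Le Potier; for elliptic
bundles, it is Li's theorem, applied to the base. In the last section, we study
arbitrary stability conditions: we show that skyscraper sheaves on a positive
elliptic bundle are always stable, and deduce the remaining results. Elliptic
bundles that are not positive, such as the Iwasawa manifold, are not covered by
our method.

\section{Coherent sheaves}

Manifolds are compact and connected. We write $D(X)$ for the bounded derived
category of $\cO_X$-modules with coherent cohomology, and $K(X)$ for its
Grothendieck group. The category $D(X)$ has finite-dimensional spaces of
morphisms and satisfies Serre duality \cite[\S 5]{BV}, and $\Coh(X)$ is
noetherian. We set $\Hom^k(E,F) = \Hom(E,F[k])$; functors between derived
categories are understood to be derived.

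\subsection{Non-algebraic surfaces}

Let $X$ be a non-algebraic surface. Either $X$ contains finitely many
irreducible curves, or it is elliptic and all its curves lie in fibres;
moreover, the intersection form on $NS(X)$ is negative semi-definite
\cite[Chapters IV and VI]{BHPV}. Let $N(X)$ be the quotient of $NS(X)$ by the
kernel of this form; it is a lattice, with norm $|c| = \sqrt{-c^2}$. By a
theorem of B\u{a}nic\u{a} and Le Potier \cite{BaL}, {\em every} vector bundle
of rank $r$ on $X$ satisfies $c_1^2 - 2r\ch_2 \geq 0$. Taking double duals, we
see that this holds for torsion-free sheaves too. Let us set
\[ w := \rk - \ch_2 : K(X) \longrightarrow \tfrac{1}{2}\ZZ. \]
For a torsion-free sheaf $F$ of rank $r > 0$, we then have
\begin{equation}\label{BLP}
w(F) \geq r + \frac{|c_1(F)|^2}{2r} \geq \max\{ r, |c_1(F)| \}.
\end{equation}

\begin{definition}
A {\em degree function} is a homomorphism $d: K(X) \rightarrow \RR$ that
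vanishes on skyscraper sheaves and satisfies $\inf_C d(\cO_C) > 0$, where $C$
runs through the irreducible curves of $X$ (if any).
\end{definition}

A sheaf $F$ of dimension one with support cycle $\sum m_C C$ has
$d(F) = \sum m_C d(\cO_C)$ and $c_1(F) = \sum m_C [C]$. Only finitely many
irreducible curves have $C^2 \neq 0$; hence, there is a constant $c_0$ such
that
\begin{equation}\label{curves}
d(F) \geq 1/c_0 \quad \text{and} \quad |c_1(F)| \leq c_0\, d(F)
\end{equation}
for all sheaves $F$ of dimension one.

\begin{example}\label{Gauduchon}
Fix a Gauduchon metric on $X$, that is, a hermitian metric whose fundamental
form is $\partial\bar{\partial}$-closed \cite{Ga}. Integrating Chern forms
against this form defines a continuous homomorphism
$\deg: \Pic(X) \rightarrow \RR$, which we extend to $K(X)$ by taking
determinants; $\deg \cO_C$ is the area of $C$. If $X$ is elliptic, $\deg$
vanishes on the pullback of the Jacobian of the base, because that group is
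compact; all smooth fibres therefore have the same area. In every case, the
areas of the irreducible curves form a finite set, and $\deg$ is a degree
function.
\end{example}

\begin{lemma}\label{integral degree}
There exists a degree function with values in $\ZZ$.
\end{lemma}
\begin{proof}
In the quotient of $\Coh(X)$ by the torsion sheaves, the length of an object is
bounded by its rank; the Grothendieck group of this quotient is thus free on
the simple objects. Consequently, the subgroup $K' \subset K(X)$ generated by
torsion sheaves is a direct summand; choose a projection
$\rho: K(X) \rightarrow K'$. The group $\deg(K') \subset \RR$ is generated by
the finitely many areas of irreducible curves. Approximating its inclusion in
$\RR$ by a homomorphism to $\QQ$ and clearing denominators, we obtain a
homomorphism $h: \deg(K') \rightarrow \ZZ$ that is positive on these areas. We
take $d = h \circ \deg \circ \rho$.
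\end{proof}

\subsection{Positive elliptic bundles}

Let $B$ be a projective manifold of positive dimension and $T = \CC/\Gamma$ an
elliptic curve. A principal $T$-bundle $\pi: X \rightarrow B$ is a
{\em positive elliptic bundle} if $\pi^\ast c_1(H) = 0$ in $H^2(X,\RR)$ for
some ample line bundle $H$ on $B$. The fibres of $\pi$ are then homologous to
zero over $\QQ$, since the class of a point of $B$ is proportional to a power
of $c_1(H)$.

\begin{example}
The complement of the zero section in an ample line bundle, divided by a
homothety of modulus different from $1$, is a positive elliptic bundle. For
$B = \mathbb{P}^{n-1}$, one obtains in this way the classical Hopf manifolds of
dimension $n$; if $K_B$ is trivial, one obtains non-K\"ahler manifolds with
trivial canonical bundle. Other examples are the Calabi--Eckmann manifolds
$S^{2p+1} \times S^{2q+1} \rightarrow \mathbb{P}^p \times \mathbb{P}^q$, and
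all non-K\"ahler principal elliptic bundles over curves.
\end{example}

\subsubsection{The Fourier--Mukai transform}

Let $e \in H^2(B,\Gamma)$ be the Chern class of a positive elliptic bundle. The
inclusion $\Gamma \subset \CC$ sends $e$ to a class without $(0,2)$-part, and
some real linear form on $\Gamma$ sends it to $c_1(H)$. These two forms span
$\Hom(\Gamma,\CC)$, so that $e$ is of type $(1,1)$. The group
$\GG = (\Gamma \otimes \CC)/\Gamma \cong (\CC^\ast)^2$ maps onto $T$ with
kernel $\UU \cong \CC$. By the Lefschetz theorem, there is a principal
$\GG$-bundle with Chern class $e$. The associated $T$-bundle differs from $X$
by a class in $H^1(B,\cO_B)$, which lifts to $H^1(B,\Gamma \otimes \cO_B)$.
Hence, $X = P/\UU$ for a principal $\GG$-bundle $P$ on $B$.

The characters $u \in \Hom(\UU,\CC^\ast) \cong \CC$ define line bundles $M_u$
on $X$, which form a line bundle $M$ on $X \times \CC$. The characters of $\GG$
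restrict to a lattice $\Lambda \subset \CC$, and restriction of $M_u$ to a
fibre identifies $\CC/\Lambda$ with $T^\ast = \Pic^0(T)$. For
$\lambda \in \Lambda$, we have $M_\lambda = \pi^\ast L_\lambda$, where
$L_\lambda$ is the line bundle on $B$ associated to $P$ and $\lambda$. By
positivity, some $L_\lambda$ is ample.

A {\em twisted sheaf} on $J = B \times T^\ast$ is a coherent sheaf $F$ on
$B \times \CC$, together with isomorphisms between its pullback under
translation by $\lambda$ and $F \otimes L_\lambda$, for $\lambda \in \Lambda$,
that satisfy the cocycle condition. In other words, the twist is the
obstruction to the descent of $M$ to $X \times_B J$. Let $\cD$ be the
corresponding derived category. The twisted Fourier--Mukai transform
\[ \Phi: D(X) \longrightarrow \cD, \qquad
E \longmapsto (\pi \times 1)_\ast(E \otimes M), \]
is an equivalence \cite[\S 4]{BHT}, \cite{Be}; locally over $B$, it is Mukai's
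equivalence for $T$. It sends $\cO_x$ to a line bundle on
$\{\pi(x)\} \times T^\ast$, and the line bundles of degree zero on fibres of
$\pi$ to the objects $\cO_y[-1]$, $y \in J$.

For each $t \in T^\ast$, we fix a lift to $\CC$ and a local coordinate $\zeta$
centred at $t$. Twisted sheaves are then ordinary sheaves near
$B \times \{t\}$, and we have a functor $i_{t\ast}: D(B) \rightarrow \cD$ with
left adjoint $i_t^\ast$ and right adjoint $i_t^\ast[-1]$. For a twisted sheaf
$F$, the cohomology of $i_t^\ast F$ consists of $\ker \zeta$ in degree $-1$ and
$F/\zeta F$ in degree $0$. For $A \in D(B)$, there is a triangle
\begin{equation}\label{self}
A[1] \rightarrow i_t^\ast i_{t\ast} A \rightarrow A.
\end{equation}

\subsubsection{Spectral covers}

We call a twisted sheaf {\em vertical} if its support has finite image in
$T^\ast$, and {\em horizontal} if its support is finite over $T^\ast$; it is
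both precisely when it has finite length. Every twisted sheaf $F$ has a largest
vertical subsheaf $F^v$, and we set $F^h = F/F^v$.

\begin{lemma}\label{support}
The sheaf $F^h$ is horizontal.
\end{lemma}
\begin{proof}
It is flat over $\CC$. Choose $\lambda$ with $L_\lambda$ ample. The Hilbert
polynomial $k \mapsto \chi(F^h_u \otimes L_\lambda^k)$ of the restriction to
$B \times \{u\}$ is independent of $u$. Since
$F^h_{u+\lambda} \cong F^h_u \otimes L_\lambda$, this polynomial is periodic,
hence constant, and $F^h_u$ has finite support.
\end{proof}

Let $\cH$ be the abelian category of horizontal sheaves. For $G \in \cH$, we
denote by $m(G)$ the length of its restriction to a general slice
$B \times \{t\}$; this is additive, and vanishes only on sheaves of finite
length.

\begin{lemma}\label{ell}
There is a homomorphism $\ell: K(\cH) \rightarrow \ZZ$ that coincides with the
length on sheaves of finite length, and vanishes on $\Phi(\cO_x)$ for at least
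one point $x$ of each fibre of $\pi$.
\end{lemma}
\begin{proof}
Let $\cH_0 \subset \cH$ be the subcategory of sheaves of finite length. Objects
of $\cH/\cH_0$ have length at most $m$. In the localisation sequence
\cite[\S 5]{Q}
\[ K_1(\cH/\cH_0) \rightarrow K(\cH_0) \rightarrow K(\cH) \rightarrow
K(\cH/\cH_0) \rightarrow 0, \]
the last group is therefore free on the simple objects, and the first is
generated by their automorphisms, by d\'evissage. Such an automorphism has the
form $h = fg^{-1}$, where $f,g: G' \rightarrow G$ are injections of horizontal
sheaves, flat over $\CC$, with cokernels in $\cH_0$; up to sign, its image in
$K(\cH_0)$ is $[\coker f] - [\coker g]$.

The direct images of $G'$ and $G$ on $\CC$ are vector bundles. The determinant
of $h$ on $H^0(G_u)$ is a meromorphic function of $u$, whose order at a point
is the difference of the lengths of $\coker f$ and $\coker g$ over that point.
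It is $\Lambda$-periodic, because $L_\lambda$ is trivial near the finite
support of $G_u$. As the divisor of an elliptic function has degree zero,
$\coker f$ and $\coker g$ have the same length on $J$.

The length thus descends to the image of $K(\cH_0)$ in $K(\cH)$. We extend it
by zero on a set of representatives of the simple objects of $\cH/\cH_0$,
chosen to contain one sheaf $\Phi(\cO_x)$ for each fibre of $\pi$.
\end{proof}

\section{Stability conditions}

\subsection{Central charges and support}

We refer to \cite{Br1} for the basic notions. A {\em stability function} on an
abelian category is an additive function $Z$ that sends every non-zero object
to $\RR_{>0}e^{i\pi\phi}$ for some phase $\phi \in (0,1]$. A stability function
with Harder--Narasimhan filtrations on the heart of a bounded t-structure
determines a pair $\sigma = (Z,\cP)$, where $\cP(\phi)$ is the category of
semistable objects of phase $\phi \in \RR$, and the heart is $\cP(0,1]$. We
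call $\sigma$ a {\em pre-stability condition} if it is locally finite, in which
case the categories $\cP(\phi)$ have finite length. Local finiteness is
automatic when $|Z|$ has a positive lower bound on semistable objects. The
group $\CC$ acts on pre-stability conditions by rescaling $Z$ and shifting
phases.

\begin{definition}
Let $v: K(X) \rightarrow V$ be a homomorphism to a finite-dimensional normed
real vector space. A {\em stability condition with respect to $v$} is a
pre-stability condition on $D(X)$ such that $Z$ is a linear function of $v$ and
the {\em support property} \cite{KS} holds: there is a constant $\kappa$ with
$\|v(E)\| \leq \kappa |Z(E)|$ for all semistable $E$. It is {\em integral} if
the image of $v$ is a lattice.

A pre-stability condition is {\em numerical} if $Z(E)$ depends only on
$\ch(E) \in H^\ast(X,\QQ)$, and {\em geometric} if the sheaves $\cO_x$,
$x \in X$, are all stable of the same phase.
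\end{definition}

Integral stability conditions are the stability conditions of \cite{Li} and of
most of the recent literature.

Given a stability function $Z$, we say that an object $E$ is {\em left finite}
if, for every $c \in \RR$, the subobjects $F \subset E$ with $\Re Z(F) \leq c$
give only finitely many values $Z(F)$.

\begin{lemma}\label{HN}
An extension of left finite objects is left finite. If all objects are left
finite, then Harder--Narasimhan filtrations exist.
\end{lemma}
\begin{proof}
If $E' \subset E$ and $F \subset E$, then $Z(F)$ is the sum of the values of
$Z$ on a subobject of $E'$ and on a subobject of $E/E'$. When $E'$ and $E/E'$
are left finite, both real parts are bounded below, so that a bound on their
sum bounds each of them.

By \cite[Proposition 2.4]{Br1}, the filtrations exist if no object $E$ has an
infinite descending chain of subobjects with strictly increasing phases, or an
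infinite chain of successive quotients with strictly decreasing phases. The
subobjects in the first case, and the kernels in the second, have phase at
least that of $E$ and imaginary part at most $\Im Z(E)$. Their real parts are
therefore bounded above, and only finitely many values of $Z$ occur.
\end{proof}

\subsection{Surfaces}

Let $X$ be a non-algebraic surface. Instead of tilting $\Coh(X)$ at a slope, as
one does in the projective case, we tilt it along torsion sheaves only. Let
$\cT$ consist of the sheaves of dimension at most one all of whose non-zero
quotients have $\ch_2 > 0$. This class contains the sheaves of finite length
and is closed under quotients and extensions; as $\Coh(X)$ is noetherian, it
belongs to a torsion pair $(\cT,\cF)$. All torsion-free sheaves lie in $\cF$.

Note that a torsion sheaf $A \in \cF$ has $\ch_2(A) \leq 0$. Otherwise, choose
a subsheaf $A' \subset A$ with $\ch_2(A') > 0$ whose support cycle is minimal.
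A non-zero quotient of $A'$ with $\ch_2 \leq 0$ would have dimension one, and
its kernel would contradict minimality; thus $A' \in \cT$, which is impossible.

Consider the heart
\[ \cB := \{ E \in D(X) \ : \ H^0(E) \in \cF, \ H^1(E) \in \cT, \
H^j(E) = 0 \text{ for } j \neq 0,1 \}. \]

\begin{proposition}\label{tilt}
Let $d$ be a degree function. Then $Z = -d + iw$ and $\cB$ define a geometric
stability condition with respect to
\[ v = (\rk, c_1, \ch_2, d): K(X) \longrightarrow
\RR \oplus N(X)_\RR \oplus \RR \oplus \RR. \]
\end{proposition}
\begin{proof}
An object $E \in \cB$ has a filtration in $\cB$ with successive factors $A$,
$F$ and $Q[-1]$, where $A$ is the torsion subsheaf of $H^0(E)$,
$F = H^0(E)/A$, and $Q = H^1(E)$. We have $w(A) \geq 0$, and $w$ is positive on
the other two factors when they are non-zero. So $w(E) \geq 0$; if $w(E) = 0$
and $E \neq 0$, then $E = A$ has dimension one and $d(E) \geq 1/c_0$. Hence,
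$Z$ is a stability function, and $|Z| \geq \min\{1/2, 1/c_0\}$ on non-zero
objects of $\cB$.

We check the chain conditions of \cite[Proposition 2.4]{Br1}. Along a
descending chain of subobjects, $w$ is eventually constant; the successive
quotients then have phase $1$, and the phases can no longer increase. Along a
chain of quotients $E_1 \rightarrow E_2 \rightarrow \cdots$, we may likewise
assume that $w$ is constant. The kernels of $E_1 \rightarrow E_j$ are then
sheaves; they form an ascending chain of subsheaves of $H^0(E_1)$, which is
stationary.

Suppose that $E$ is semistable and $w(E) > 0$. Comparing the phase of $E$ with
those of the subobject $A$ and of the quotient $Q[-1]$, we find
\[ d(A) \leq d(E)\,\frac{w(A)}{w(E)} \leq |d(E)|, \qquad
d(Q) \leq -d(E)\,\frac{w(Q[-1])}{w(E)} \leq |d(E)|. \]
The outer bounds are obvious if $w(E) = 0$. By \eqref{BLP} and \eqref{curves},
\[ 0 \leq \rk E \leq w(E) \quad \text{and} \quad
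|c_1(E)| \leq w(E) + 2c_0|d(E)|. \]
As $\ch_2 = \rk - w$, this proves the support property.

Finally, $\cO_x[-1] \in \cB$ has $Z = i$. A non-zero subobject has the form
$Q[-1]$, where the kernel of $Q \rightarrow \cO_x$ lies in $\cF$. If $Q$ has
finite length, then $Q = \cO_x$; if not, $\Re Z(Q[-1]) = d(Q) > 0$. Therefore,
$\cO_x[-1]$ is stable of phase $1/2$.
\end{proof}

\begin{theorem}\label{surfaces}
Every compact complex surface carries a geometric integral stability condition.
If the surface is not algebraic, then every Gauduchon metric also defines a
geometric stability condition with respect to $(\rk,c_1,\ch_2,\deg)$, with
central charge $-\deg + i(\rk - \ch_2)$.
\end{theorem}
\begin{proof}
For projective surfaces, see \cite{Br2,AB} and \cite[\S 6]{MS}. For the others,
apply Proposition \ref{tilt} to the degree functions of Lemma
\ref{integral degree} and Example \ref{Gauduchon}.
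\end{proof}

\subsection{Elliptic bundles}

Let $\pi: X \rightarrow B$ be a positive elliptic bundle. We use the following
theorem of Li \cite{Li} (see also \cite{LLL}): {\em a complex projective
manifold $B$ carries a geometric stability condition $\sigma_B = (Z_B,\cP_B)$
with respect to a homomorphism $v_B$, depending only on the Chern character,
from $K(B)$ to a lattice $\Xi$.} We regard $Z_B$ as a linear map on $\Xi_\RR$,
set $p = v_B(\cO_b)$, and normalise $\sigma_B$ so that $Z_B(p) = -1$ and the
sheaves $\cO_b$ have phase $1$. They are then simple objects of the heart
$\cP_B(0,1]$.

\subsubsection{The heart}

Let $\cA$ be the heart of any bounded t-structure on $D(B)$ in which all the
$\cO_b$ are simple objects. Subobjects and quotients in $\cA$ of a sheaf of
finite length are then sheaves of finite length. Let $\cS \subset \cD$ be the
union of $\cH$ and of the categories $i_{t\ast}\cA$, $t \in T^\ast$; we call
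these categories the {\em pieces} of $\cS$.

\begin{proposition}\label{heart}
The closure $\cB$ of $\cS$ under extensions is the heart of a bounded
t-structure on $\cD$. The subobjects in $\cB$ of an object of a piece are its
subobjects in that piece.
\end{proposition}
\begin{proof}
Let $A, A' \in \cA$ and $G \in \cH$. The cohomology sheaves of $i_t^\ast G$
have finite length, and so lie in $\cA$. By adjunction and \eqref{self}, there
are no morphisms of negative degree between objects of $\cS$, and
\begin{align*}
\Hom(i_{t\ast}A, i_{t\ast}A') &= \Hom_\cA(A,A'), \\
\Hom(G, i_{t\ast}A) &= \Hom_\cA(G/\zeta G, A), \\
\Hom(i_{t\ast}A, G) &= \Hom_\cA(A, \ker(\zeta|_G)).
\end{align*}
In the last two cases, the image in $\cA$ of a morphism is a sheaf of finite
length, which belongs to both pieces. There are no morphisms between different
slices. Hence, every morphism $f: S \rightarrow S'$ in $\cS$ factors through an
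object $I$, with exact sequences
\[ 0 \rightarrow N \rightarrow S \rightarrow I \rightarrow 0, \qquad
0 \rightarrow I \rightarrow S' \rightarrow C \rightarrow 0 \]
in the pieces of $S$ and of $S'$, respectively. By the octahedral axiom, there
is a triangle $N[1] \rightarrow \operatorname{Cone}(f) \rightarrow C$.

We now argue as in \cite[\S 1.3]{BBD}. Write $\mathcal{X} \ast \mathcal{Y}$ for
the class of middle terms of triangles whose first and third terms lie in
$\mathcal{X}$ and $\mathcal{Y}$; this operation is associative. What precedes
shows that $\cS[n] \ast \cS[n'] \subset \cS[n'] \ast \cS[n]$ for $n < n'$: the
triangle splits if $n' > n+1$, and its middle term is a shift of some
$\operatorname{Cone}(f)$ if $n' = n+1$. A vertical sheaf is filtered by objects
of the form $i_{t\ast}F$; by Lemma \ref{support}, every object of $\cD$ thus
lies in some $\cS[n_1] \ast \cdots \ast \cS[n_k]$. We can rearrange the factors
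so that $n_1 \geq \cdots \geq n_k$, and $\cB$ is a heart by
\cite[Lemma 3.2]{Br1}.

Let $F \subset S'$ be a subobject in $\cB$, with $S' \in \cS$, and filter $F$
by objects of $\cS$. The first step is a monomorphism $S \rightarrow S'$, so
that $N = 0$ and $S'/S = C$ is a quotient of $S'$ in its piece. By induction on
the length of the filtration, applied to $F/S \subset C$, the same is true of
$S'/F$. This proves the last statement.
\end{proof}

\subsubsection{The central charge}

From now on, $\cA = \cP_B(0,1]$. By d\'evissage, the Grothendieck group of
vertical sheaves is $\bigoplus_t K(B)$. We define a function $v = (v_1,m)$,
with values in $\Xi \oplus \ZZ$, on vertical and on horizontal sheaves by
\[ v(i_{t\ast}A) = (v_B(A), 0) \quad \text{and} \quad
v(G) = (\ell(G)\,p, m(G)). \]
The two formulas agree on sheaves of finite length.

\begin{lemma}
The function $v$ extends to a homomorphism $K(\cD) \rightarrow \Xi \oplus \ZZ$.
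\end{lemma}
\begin{proof}
Set $v(F) = v(F^v) + v(F^h)$, and let
$0 \rightarrow F_1 \rightarrow F_2 \rightarrow F_3 \rightarrow 0$ be an exact
sequence of twisted sheaves. The subcomplex $F_\bullet^v$ has a single
cohomology sheaf $N$, in the last position; the quotient complex $F_\bullet^h$
then has the single cohomology sheaf $N$ in the middle position. Being vertical
and horizontal, $N$ has finite length, and its two contributions to
$v(F_1) - v(F_2) + v(F_3)$ cancel.
\end{proof}

We set $Z := Z_B \circ v_1 + im$. Then $Z(i_{t\ast}A) = Z_B(A)$ and
$Z(G) = -\ell(G) + im(G)$, so that $Z$ is a stability function on $\cB$.

\begin{lemma}\label{left finite}
Every object of $\cB$ is left finite.
\end{lemma}
\begin{proof}
By Lemma \ref{HN} and Proposition \ref{heart}, it suffices to treat the factors
of suitable filtrations inside each piece. A horizontal sheaf is filtered by
sheaves $G$ whose non-zero subsheaves all have finite colength; on these
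subsheaves, $Z$ takes values in $Z(G) + \ZZ_{\geq 0}$.

An object of $\cA$ is filtered by semistable ones. Let $A$ be semistable of
phase $\phi$, and let $A' \subset A$ satisfy $\Re Z_B(A') \leq c$. The
Harder--Narasimhan factors $A_j$ of $A'$ have phases in $(0,\phi]$. If
$\phi < 1$, projection to the ray of phase $\phi/2$ gives
\[ \sum |Z_B(A_j)| \leq c + \tan(\pi\phi/2) \Im Z_B(A). \]
If $\phi = 1$, the sum is at most $|Z_B(A)|$. By the support property,
$v_B(A')$ lies in a bounded subset of the lattice $\Xi$.
\end{proof}

We thus obtain a pair $\sigma = (Z,\cP)$ on $\cD$. By Proposition \ref{heart},
$i_{t\ast}\cP_B(\phi) \subset \cP(\phi)$ for all $\phi$.

\subsubsection{The support property}

A semistable object may have vertical and horizontal factors whose central
charges nearly cancel. We control it by showing that it remains in the heart
when $\sigma_B$ is deformed. Let $\kappa$ be the constant in the support
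property of $\sigma_B$.

\begin{lemma}\label{deform}
There is an $\varepsilon_0 \in (0,1/6)$ with the following property. Let
$0 < \varepsilon < \varepsilon_0$, and let $\mu: \Xi_\RR \rightarrow \RR$ be
linear, with $\mu(p) = 0$ and $\|\mu\| < \sin(\pi\varepsilon)/\kappa$. Then,
there is a heart $\cA' \subset \cP_B(-\varepsilon, 1+\varepsilon)$ of a bounded
t-structure on which $\Im Z_B + \mu \geq 0$, and in which all the $\cO_b$ are
simple objects.
\end{lemma}
\begin{proof}
For small $\varepsilon_0$, the deformation theorem \cite[Theorem 7.1]{Br1}
gives a pre-stability condition $\sigma' = (Z_B + i\mu, \cP')$ such that the
distance between $\cP'$ and $\cP_B$ is less than $\varepsilon$. We take
$\cA' = \cP'(0,1]$, and must show that $\cO_b$ is $\sigma'$-stable; its phase
is then $1$.

The $\sigma_B$-semistable objects with $|Z_B| \leq 2$ have finitely many
classes in $\Xi$. We can therefore assume that those with phase within
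$2\varepsilon_0$ of $1$ have phase exactly $1$. Decompose $\cO_b$ into
$\sigma'$-stable factors, and these into $\sigma_B$-semistable factors $A_j$.
The phases of the $A_j$ are within $2\varepsilon < 1/3$ of $1$, and
$\sum Z_B(A_j) = -1$; hence, $|Z_B(A_j)| \leq 2$ and $A_j \in \cP_B(1)$. All
$\sigma'$-stable factors of $\cO_b$ thus lie in $\cP_B(1)$, where $\cO_b$ is
simple, so that there is only one.
\end{proof}

We can now prove the main result of the section.

\begin{theorem}\label{bundles}
Every positive elliptic bundle over a projective manifold carries a geometric
integral stability condition.
\end{theorem}
\begin{proof}
We show that $\sigma$ has the support property with respect to $v$; as $v$
takes values in a lattice, local finiteness follows. Let $E \in \cB$ be
semistable of phase $\phi$. If $\phi = 1$, then $\Im Z$ vanishes on all factors
of $E$ in $\cS$; so $E$ is an extension of objects $i_{t\ast}A$ with
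$A \in \cP_B(1)$, and $\|v(E)\| \leq \kappa|Z(E)|$.

Suppose that $\phi < 1$, and set
$\varepsilon_1 = \min\{\phi, 1-\phi, \varepsilon_0\}$. Take
$\varepsilon < \varepsilon_1$, and $\mu$, $\cA'$ as in Lemma \ref{deform}. Let
$\cB'$ be the heart that Proposition \ref{heart} associates to $\cA'$. Checking
on generators, we see that $\cB' \subset \cP(-\varepsilon, 1+\varepsilon)$ and
that $\Im Z + \mu \circ v_1 \geq 0$ on $\cB'$. Since
$\varepsilon < \phi < 1 - \varepsilon$, there are no non-zero morphisms from
$\cB'[k]$ to $E$, or from $E$ to $\cB'[-k]$, for $k \geq 1$. This means that
$E \in \cB'$. Applying this to $\mu$ and to $-\mu$, we obtain
\[ |\mu(v_1(E))| \leq \Im Z(E) = |Z(E)| \sin(\pi\phi). \]
We take the supremum over $\mu$ and $\varepsilon$, and find
\[ \operatorname{dist}(v_1(E), \RR p) \leq
\frac{\kappa \sin(\pi\phi)}{\sin(\pi\varepsilon_1)}\,|Z(E)| \leq
\frac{\kappa}{\sin(\pi\varepsilon_0)}\,|Z(E)|. \]
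As $\Re Z(E) = \Re Z_B(v_1(E))$ and $Z_B(p) = -1$, the component of $v_1(E)$
along $p$ is also bounded by a constant times $|Z(E)|$. Finally,
$0 \leq m \leq \Im Z$ on $\cB$. This proves the support property.

Let us transport $\sigma$ to $D(X)$ by $\Phi$. If $x$ and $x'$ lie on the same
fibre $T$ of $\pi$, then $[\cO_{x'}] - [\cO_x] = [\cO_T(x'-x)] - [\cO_T]$, and
the transforms of the last two sheaves both have $v = (-p,0)$. By Lemma
\ref{ell}, $Z(\Phi(\cO_x)) = i$ for every $x \in X$. The proper non-zero
subobjects of $\Phi(\cO_x)$ are subsheaves of finite colength $k > 0$, with
$Z = i + k$. Hence, $\cO_x$ is stable of phase $1/2$.
\end{proof}

\begin{remark}
The homomorphism $v$ depends on the lifts of the points $t \in T^\ast$ and on
$\ell$. For a product of $B$ with a curve, stability conditions were
constructed by Liu \cite{Liu}; that construction starts from a constant family
of t-structures over the curve, which is not available here because the twist
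identifies $D(B)$ with itself by $\otimes L_\lambda$.
\end{remark}

\section{Spaces of stability conditions}

\subsection{Skyscraper sheaves}

The first lemma is a variant of \cite[Lemma 10.1]{Br2}.

\begin{lemma}\label{amplitude}
Let $(Z,\cP)$ be a pre-stability condition on a manifold $X$ of dimension
$n \geq 2$, and let $Y \subset X$ be a subset such that $\cO_x$ is stable of
phase $1$ for all $x \in Y$.

(i) If $A$ is stable of phase in $(0,1]$ and $x \in Y$, then either
$A \cong \cO_x$, or $A$ is isomorphic near $x$ to a complex of free sheaves in
degrees $1-n, \dots, 0$.

(ii) Every sheaf $F$ of dimension at most one with support in $Y$ lies in
$\cP(0,1]$.
\end{lemma}
\begin{proof}
If $A \not\cong \cO_x$, then $\Hom^j(A,\cO_x) = 0$ for $j < 0$ and
$\Hom^j(\cO_x,A) = 0$ for $j \leq 0$. By Serre duality, $\Hom^j(A,\cO_x)$
vanishes unless $0 \leq j \leq n-1$, and a minimal free resolution at $x$ gives
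(i).

Since the support of $F$ has dimension at most one, (i) implies that
$\Hom^j(A,F)$ and $\Hom^j(A,F \otimes K_X)$ vanish unless $0 \leq j \leq n$;
this is also true if $A$ is a skyscraper sheaf. By Serre duality,
$\Hom(A[k],F) = \Hom(F,A[-k]) = 0$ for $k \geq 1$. As $A$ is arbitrary, (ii)
follows.
\end{proof}

On projective manifolds with finite Albanese map, Fu, Li and Zhao \cite{FLZ}
proved the stability of skyscraper sheaves from Polishchuk's theorem \cite{Po}
that $\Pic^0$ fixes every numerical stability condition. The group $\Pic^0(X)$
need not fix our stability conditions, but a first-order form of their idea
still applies.

\begin{proposition}\label{points}
For any pre-stability condition on a positive elliptic bundle $X$, all the
sheaves $\cO_x$ are stable. If $Z(\cO_x)$ is independent of $x$, then their
phase is constant along each fibre of $\pi$; if moreover $X$ is a surface, it
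is constant on $X$.
\end{proposition}
\begin{proof}
Suppose that $\cO_x$ is not stable. Then, there is a triangle
\[ A \rightarrow \cO_x \rightarrow C, \qquad A, C \neq 0, \quad
\Hom^{\leq 0}(A,C) = 0. \]
Indeed, if $\cO_x$ is not semistable, we take for $A$ its first
Harder--Narasimhan factor. Otherwise, we choose a stable subobject $S$ of the
same phase, and take the largest subobject $A$ that is an iterated extension of
copies of $S$. Here $C \neq 0$, since a composition
$\cO_x \twoheadrightarrow S \hookrightarrow \cO_x$ would be an isomorphism.
Both maps of the triangle are non-zero, because $\Hom^{-1}(A,C) = 0$.

The derivative of the family $M_u$ is a class $\xi \in H^1(X,\cO_X)$ that is
non-zero on every fibre of $\pi$. It defines natural morphisms
$\xi_E: E \rightarrow E[1]$, and $\xi_{\cO_x} = 0$. Therefore, $\xi_A$ factors
through $C \rightarrow A[1]$, and vanishes because $\Hom(A,C) = 0$. If the
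support of $A$ contained a fibre $T$, the restriction of $A$ to $T$ would have
a shift of a non-zero vector bundle $V$ as a direct summand; taking the trace
of $\xi|_T \otimes 1_V = 0$ would give $\xi|_T = 0$. The support of $A$ is thus
finite over $B$, and $\pi^\ast H$ is ample on it. As $c_1(\pi^\ast H) = 0$,
this support is a finite set; so is that of $C$.

Let $A_x$ and $C_x$ be the summands supported at $x$. Let $k$ be the highest
degree in which $A_x$ has cohomology, and $l$ the lowest degree in which $C_x$
does. The maps of the triangle being non-zero, we have $l \leq 0 \leq k$. But
\[ \Hom^{l-k}(A_x,C_x) = \Hom(H^k(A_x),H^l(C_x)) \neq 0, \]
a contradiction. Hence, $\cO_x$ is stable, of some phase $\phi_x$.

Now assume that $Z(\cO_x)$ is constant; we may suppose that all $\phi_x$ are
odd integers. Let $H^j_\sigma$ denote cohomology with respect to $\cP(0,1]$, so
that $\cO_y$ is concentrated in the even degree $1 - \phi_y$. Fix a point $x$
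on a fibre $T$, and consider the pencil
$s_a = s_0 + as_\infty: \cO_T(-2x) \rightarrow \cO_T$, with divisors $D_a$,
where $D_0 = 2x$. The cones $\cO_{D_a}$ have cohomology in even degrees only.
For $j$ even, the following are therefore equivalent: no point $y$ of $D_a$ has
$1 - \phi_y = j$; the object $H^j_\sigma(\cO_{D_a})$ is zero; both
$H^j_\sigma(s_a)$ and $H^{j+1}_\sigma(s_a)$ are isomorphisms. If
$j \neq 1 - \phi_x$, these conditions hold for $a = 0$. They then hold for all
but finitely many $a$, because an element $1 + ah$ of a finite-dimensional
algebra is invertible for all but finitely many $a$. Only finitely many $j$ are
involved, so that $\phi_y = \phi_x$ for all but finitely many $y \in T$. Since
$x \in T$ was arbitrary, the phase is constant on $T$.

Finally, let $X$ be a surface. Some stable factor $E$ of $\cO_X$ has support
$X$; let $\psi$ be its phase. There is a $j$ such that
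$\Hom^j(E,\cO_x) \neq 0$ for general $x$, and hence for all $x$ by
semi-continuity. Serre duality gives $\psi < \phi_x + j < \psi + 2$, which
determines the odd integer $\phi_x$.
\end{proof}

\subsection{Numerical stability conditions}

\begin{theorem}\label{no numerical}
A positive elliptic bundle has no numerical pre-stability condition.
\end{theorem}
\begin{proof}
Suppose that there is one, and let $T$ be a fibre. By Proposition \ref{points},
we can assume that the points of $T$ are stable of phase $1$. Then
$\cO_T \in \cP(0,1]$ by Lemma \ref{amplitude}, so that $Z(\cO_T) \neq 0$.
However, $\ch(\cO_T) = \pi^\ast \ch(\cO_b) = 0$.
\end{proof}

\begin{theorem}\label{numerical surfaces}
A compact complex surface $X$ has a geometric numerical stability condition if
and only if no non-zero effective divisor has zero class in $H^2(X,\QQ)$.
\end{theorem}
\begin{proof}
If $D$ is such a divisor, then $\ch(\cO_D) = 0$, and we conclude from Lemma
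\ref{amplitude} as above. Suppose that there is none. The projective case being
known, assume that $X$ is not algebraic. The irreducible curves then have
finitely many classes, and no non-trivial combination of these with
non-negative coefficients is zero. Hence, some integral linear form is positive
on all of them. Its composition with $c_1$ is a degree function, to which we
apply Proposition \ref{tilt}.
\end{proof}

For instance, Inoue surfaces without curves have numerical stability
conditions, whereas classical Hopf surfaces and primary Kodaira surfaces have
none.

\subsection{Elliptic surfaces}

Let $X$ be a non-K\"ahler principal elliptic bundle over a curve $B$. By Lemma
\ref{support}, every twisted sheaf on the surface $J$ has dimension at most
one. Set $\Psi = \Phi[1]$. For $E \in D(X)$, let $s(E) \in NS(J)$ be the
alternating sum of the classes of the support cycles of the cohomology sheaves
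of $\Psi(E)$; for a vector bundle, this is the class of its spectral curve. We
fix a Gauduchon metric for which the fibres of $\pi$ have area $1$, and denote
by $\Stab(X)$ the space of stability conditions with respect to
\[ v = (s, \deg): K(X) \longrightarrow NS(J)_\RR \oplus \RR. \]
By the deformation theorem, it is a complex manifold on which the central
charge is a local coordinate.

\begin{remark}
The class $s(E)$ carries the same information as $\ch(E)$. Its intersection
numbers with $\{b\} \times T^\ast$ and $B \times \{t\}$ are $\rk E$ and
$-\ch_2(E)$, and its component in $\Hom(\operatorname{Jac}(B),T^\ast)$
corresponds, up to sign, to $c_1(E)$ modulo torsion \cite{BU}.
\end{remark}

In rank two, the next lemma is due to Br\^{\i}nz\u{a}nescu and Moraru
\cite[\S\S 2 and 3]{BM1}.

\begin{lemma}\label{irreducible}
Let $S \subset J$ be an irreducible curve that dominates $B$. Then, there is a
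vector bundle $E$ on $X$ with $s(E) = [S]$ that has no subsheaf $E'$ with
$0 < \rk E' < \rk E$.
\end{lemma}
\begin{proof}
The twist is trivial on the normalisation of $S$, since $H^2(\cO^\ast)$
vanishes on a curve. There is thus a twisted sheaf $G$ that is torsion-free of
rank one on $S$. It is finite and flat over $B$, so that $E = \Psi^{-1}(G)$ is
a vector bundle, semistable of degree zero on every fibre. Let $E'$ be a
subsheaf of intermediate rank. The fibres are homologous to zero; hence, $E'$
and $E/E'$ have degree zero on the general fibre, and are semistable there.
Over a non-empty open subset of $B$, the transform $\Psi$ then exhibits $G$ as
an extension of two sheaves of dimension one, which is impossible.
\end{proof}

\begin{theorem}\label{stab}
Let $\beta, \omega \in NS(J)_\RR$, with $\omega$ ample. The central charge
\[ Z_{\beta,\omega} = -\deg + (\beta + i\omega) \cdot s \]
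and the heart formed by the objects $\Psi^{-1}(F)$, for $F$ a twisted sheaf,
define a point $\sigma_{\beta,\omega}$ of $\Stab(X)$. Together with the action
of $\CC$, this gives a biholomorphism
\[ \CC \times \{ \beta + i\omega \in NS(J)_\CC \ : \ \omega \text{ is ample} \}
\longrightarrow \Stab(X). \]
In particular, $\Stab(X)$ is contractible, and all its points are geometric.
\end{theorem}
\begin{proof}
On twisted sheaves, $Z_{\beta,\omega}$ is minus the length in dimension zero
and has positive imaginary part in dimension one. Every twisted sheaf is
filtered by sheaves whose non-zero subsheaves have finite colength, and is
therefore left finite. As $\omega$ is ample, $\|s\|$ is bounded by a constant
times $\omega \cdot s$ on effective classes. This gives the support property
and a positive lower bound for $|Z_{\beta,\omega}|$ on the heart. So
$\sigma_{\beta,\omega} \in \Stab(X)$; note that the structure sheaf $\cO_T$ of
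a fibre is a simple object of its heart.

Conversely, let $\sigma = (Z,\cP) \in \Stab(X)$. It is geometric by Proposition
\ref{points}, and we may assume that $Z(\cO_x) = -1$ and that $\cO_x$ has phase
$1$. By Lemma \ref{amplitude}, the objects of $\cA = \cP(0,1]$ have cohomology
in degrees $-1$ and $0$ only, with $H^{-1}$ torsion-free. As in
\cite[Lemma 10.1]{Br2}, $\cA$ is then the tilt of $\Coh(X)$ at the torsion pair
\[ \cT = \Coh(X) \cap \cA, \qquad \cF = \Coh(X) \cap \cA[-1], \]
and $\cF$ consists of torsion-free sheaves. Set $z = Z(\cO_T)$. The sheaves
$\cO_T(kx)$ lie in $\cA$ and have central charge $z - k$ for all $k \in \ZZ$;
thus, $\Im z > 0$. Since $v(\cO_T) = (0,1)$, we can write
$Z = -z\,Z_{\beta,\omega}$ for unique real classes $\beta$ and $\omega$.

We claim that $\omega$ is ample. Evaluating on $\cO_x$, we find that its
intersection number with $\{b\} \times T^\ast$ is $\Im z/|z|^2 > 0$. Let $S$ be
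an irreducible curve dominating $B$, and $E$ a bundle as in Lemma
\ref{irreducible}. Tensoring by $M_u$ does not change $s(E)$. On the other
hand, $u \mapsto \deg M_u$ is a real linear form, which is non-zero because
some $M_\lambda$ is the pullback of an ample line bundle. We can therefore
arrange that $\Im Z(E) = 0$. As $E$ has no subsheaves of intermediate rank, it
lies in $\cT$ or in $\cF$; that is, $E \in \cP(1)$ or $E \in \cP(0)$. The first
case cannot occur, for $\cP(1)$ has finite length and $E$ maps non-trivially to
each of the simple objects $\cO_x$. Consequently, $E$ is semistable with
$Z(E) > 0$, and the support property gives
\[ \omega \cdot S = \frac{\Im z}{|z|^2}\, Z(E) \geq c\,\|[S]\| \]
for a constant $c > 0$ independent of $S$. The claim follows from Kleiman's
criterion.

Some translate $\sigma'$ of $\sigma_{\beta,\omega}$ now has central charge $Z$
and gives phase $1$ to the skyscraper sheaves; let $(\cT',\cF')$ be its torsion
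pair. The image $I$ of a morphism from a sheaf in $\cT$ to a sheaf in $\cF'$
lies in $\cT \cap \cF'$. If it were non-zero, both $Z(I)$ and $-Z(I)$ would
have phase in $(0,1]$. Hence, $\cT \subset \cT'$; by symmetry, the torsion
pairs coincide and $\sigma = \sigma'$.

The map of the theorem is thus surjective. Its inverse sends $\sigma$ to
$\beta + i\omega$ and to the branch of $\log(-Z(\cO_T))$ given by the phase of
the stable object $\cO_T$. This phase is continuous on $\Stab(X)$, so that the
inverse is a local biholomorphism in the coordinate $Z$.
\end{proof}

\begin{example}
For a classical Hopf surface, $J = \mathbb{P}^1 \times T^\ast$ and the ample
cone is a quadrant; $\Stab(X)$ is then the product of $\CC$ with two copies of
the upper half-plane.
\end{example}

\begin{thebibliography}{BHPV}

\bibitem[AB]{AB} D. Arcara and A. Bertram,
{\em Bridgeland-stable moduli spaces for $K$-trivial surfaces},
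J. Eur. Math. Soc. {\bf 15} (2013), 1--38.

\bibitem[BaL]{BaL} C. B\u{a}nic\u{a} and J. Le Potier,
{\em Sur l'existence des fibr\'es vectoriels holomorphes sur les surfaces
non-alg\'ebriques}, J. Reine Angew. Math. {\bf 378} (1987), 1--31.

\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven,
{\em Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne,
{\em Faisceaux pervers}, Ast\'erisque {\bf 100} (1982).

\bibitem[Be]{Be} O. Ben-Bassat, {\em Twisting derived equivalences},
Trans. Amer. Math. Soc. {\bf 361} (2009), 5469--5504.

\bibitem[BV]{BV} A. Bondal and M. Van den Bergh,
{\em Generators and representability of functors in commutative and
noncommutative geometry}, Mosc. Math. J. {\bf 3} (2003), 1--36.

\bibitem[Br1]{Br1} T. Bridgeland,
{\em Stability conditions on triangulated categories},
Ann. of Math. {\bf 166} (2007), 317--345.

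\bibitem[Br2]{Br2} T. Bridgeland, {\em Stability conditions on K3 surfaces},
Duke Math. J. {\bf 141} (2008), 241--291.

\bibitem[BHT]{BHT} V. Br\^{\i}nz\u{a}nescu, A. D. Halanay and G. Trautmann,
{\em Vector bundles on non-Kaehler elliptic principal bundles},
Ann. Inst. Fourier {\bf 63} (2013), 1033--1054.

\bibitem[BM1]{BM1} V. Br\^{\i}nz\u{a}nescu and R. Moraru,
{\em Stable bundles on non-K\"ahler elliptic surfaces},
Comm. Math. Phys. {\bf 254} (2005), 565--580.

\bibitem[BM2]{BM2} V. Br\^{\i}nz\u{a}nescu and R. Moraru,
{\em Twisted Fourier--Mukai transforms and bundles on non-K\"ahler elliptic
surfaces}, Math. Res. Lett. {\bf 13} (2006), 501--514.

\bibitem[BU]{BU} V. Br\^{\i}nz\u{a}nescu and K. Ueno,
{\em N\'eron--Severi group for torus quasi bundles over curves},
in: Moduli of vector bundles, Lecture Notes in Pure and Appl. Math. {\bf 179},
Dekker, 1996, 11--32.

\bibitem[FLZ]{FLZ} L. Fu, C. Li and X. Zhao,
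{\em Stability manifolds of varieties with finite Albanese morphisms},
Trans. Amer. Math. Soc. {\bf 375} (2022), 5669--5690.

\bibitem[Ga]{Ga} P. Gauduchon,
{\em La 1-forme de torsion d'une vari\'et\'e hermitienne compacte},
Math. Ann. {\bf 267} (1984), 495--518.

\bibitem[HMS]{HMS} D. Huybrechts, E. Macr\`{\i} and P. Stellari,
{\em Stability conditions for generic K3 categories},
Compos. Math. {\bf 144} (2008), 134--162.

\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman,
{\em Stability structures, motivic Donaldson--Thomas invariants and cluster
transformations}, arXiv:0811.2435.

\bibitem[Li]{Li} C. Li,
{\em A remark on stability conditions on smooth projective varieties},
arXiv:2601.22994.

\bibitem[LLL]{LLL} C. Li, Z. Liu, Z. Liu, E. Macr\`{\i}, A. Perry, P. Stellari
and X. Zhao, {\em Stability conditions and moduli spaces on projective
families}, arXiv:2607.28411.

\bibitem[Liu]{Liu} Y. Liu, {\em Stability conditions on product varieties},
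J. Reine Angew. Math. {\bf 770} (2021), 135--157.

\bibitem[MS]{MS} E. Macr\`{\i} and B. Schmidt,
{\em Lectures on Bridgeland stability}, in: Moduli of curves,
Lect. Notes Unione Mat. Ital. {\bf 21}, Springer, 2017, 139--211.

\bibitem[Me]{Me} S. Meinhardt,
{\em Stability conditions on generic complex tori},
Internat. J. Math. {\bf 23} (2012).

\bibitem[Po]{Po} A. Polishchuk,
{\em Constant families of t-structures on derived categories of coherent
sheaves}, Mosc. Math. J. {\bf 7} (2007), 109--134.

\bibitem[Q]{Q} D. Quillen, {\em Higher algebraic K-theory I},
Lecture Notes in Math. {\bf 341}, Springer, 1973, 85--147.

\bibitem[Ve]{Ve} M. Verbitsky,
{\em Stable bundles on positive principal elliptic fibrations},
Math. Res. Lett. {\bf 12} (2005), 251--264.

\end{thebibliography}

\end{document}
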